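\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{coro}{Corollary}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{alphthm}{Theorem}
\renewcommand{\thealphthm}{\Alph{alphthm}}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cF}{\mathcal F}
\newcommand{\cM}{\mathcal M}
\newcommand{\cW}{\mathcal W}
\newcommand{\cL}{\mathcal L}
\newcommand{\cG}{\mathcal G}
\newcommand{\cP}{\mathcal P}
\newcommand{\cD}{\mathcal D}

\begin{document}

\title[Unique continuation for Morrey potentials]{Unique continuation for Morrey potentials \\ using weighted restriction estimates}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that unique continuation for $|\Delta u|\le V|u|$ in $\R^n$, for all subcritical Morrey potentials with integrability exponent $p$, is equivalent to a weighted restriction estimate for the sphere in $\R^{n-1}$. Using polynomial partitioning and an induction over weights, we prove this estimate for $p\ge n/\sqrt8+O(1)$, a range that goes below Wolff's exponent $(n-2)/2$ for every $n\ge5$. We also show that the estimate fails for $p<(n-1)/4$, and for some $p>1$ when $n=5$. As a corollary, unique continuation holds in all the Fefferman--Phong classes with $p>1$ only in the known cases $n\le4$.
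\end{abstract}

\maketitle

\section{Introduction}

Fourier restriction estimates have long been the main tool for proving unique continuation with singular potentials. Let $n\ge3$, and let $V\ge0$ be locally integrable on $\R^n$. We say that $V$ has the \emph{unique continuation property} (UCP) if the following holds for every connected open set $\Omega$: a complex-valued $u\in H^1_{\rm loc}(\Omega)$ that satisfies $\Delta u\in L^1_{\rm loc}(\Omega)$ and
\begin{equation}\label{ineq}
|\Delta u|\le V|u|,
\end{equation}
and that vanishes on a non-empty open subset of $\Omega$, vanishes identically.

Jerison and Kenig \cite{JK} proved unique continuation for $V\in L^{n/2}_{\rm loc}$, and no smaller Lebesgue exponent will do \cite{KN,KT2}. Less integrable potentials with the same scaling are measured by
\[
\omega_p(V,r)=\sup_{x}\; r^2\Big(\frac1{|B(x,r)|}\int_{B(x,r)}V^p\Big)^{1/p}.
\]
We write $V\in\cF_p$ if $\omega_p(V,r)\to0$ as $r\to0$. This is the Fefferman--Phong class, with the usual smallness condition built in. We write $V\in\cM_p$ if $\omega_p(V,r)\lesssim r^\eta$ for some $\eta>0$ and all $r\le1$. This is the subcritical Morrey class. Clearly $\cM_p\subset\cF_p$, and both classes grow as $p$ decreases.

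For every $p>1$, potentials in $\cF_p$ are locally small form perturbations of the Laplacian \cite{F}. This raises the question: \emph{does unique continuation hold in $\cF_p$ for every $p>1$?} Chanillo and Sawyer \cite{CS} proved it for $p>(n-1)/2$, and Wolff \cite{W} for $p>(n-2)/2$ when $n\ge4$ (both for solutions with two derivatives). So the answer is yes for $n=3,4$. See also \cite{RV}, and \cite{KS}, where the question is asked for all form-bounded potentials. To our knowledge, Wolff's exponent has not been lowered since 1990, even for $\cM_p$.

We answer the question for all $n\ge5$, and we identify what governs the range of $p$ for $\cM_p$. For example, in $\R^{10}$ Wolff's theorem requires $p>4$. We prove that the UCP holds in $\cM_p$ for $p\ge19/6$, and that it fails in $\cM_p$, hence in $\cF_p$, for $p<9/4$.

Our starting point is Shayya's paper \cite{S}. There the extension operator in $\R^3$ is estimated against all weights of dimension $\alpha$ at once. These are the functions $0\le H\le1$ with $\int_{B(x,r)}H\lesssim r^\alpha$ for $r\ge1$. Polynomial partitioning bounds the broad part, and the rest is handled by induction, because parabolic scaling turns a weight into another weight of the same dimension. We apply this scheme with $H$ a $p$-th power of the potential.

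\subsection{The main theorem}

Put $d=n-1$ and let $1\le p<d/2$. Let $\cW_p$ be the set of measurable $W:\R^d\to[0,1]$ such that
\begin{equation}\label{growth}
\int_{B(y,r)}W^p\le r^{d-2p}\qquad\text{for all }y\in\R^d
\end{equation}
and all $r\ge1$. Thus $W^p$ is a weight of dimension $d-2p$. Let $Ef(y)=\int e^{iy\cdot\xi}f(\xi)\,d\sigma(\xi)$ be the extension operator of the unit sphere $\mathbb S^{d-1}$, and let $C_p(R)$ be the best constant in
\[
\int_{B(0,R)}|Ef|^2\,W\le C_p(R)\,\|f\|_{L^2(\sigma)}^2\qquad(W\in\cW_p).
\]
Finally, set
\[
p_d=\min_{k=2,\dots,d}\;\max\Big\{\frac k2,\ \frac{d^2+dk-3d+k}{2(d+2k-3)}\Big\}.
\]

\begin{thm}\label{main}
Let $n\ge5$, $d=n-1$, and $1\le p<d/2$.

{\rm (i)} Every $V\in\cM_p$ has the UCP in $\R^n$ if and only if
\begin{equation}\label{liminf}
\liminf_{R\to\infty}\frac{\log C_p(R)}{\log R}=0.
\end{equation}
If every $V\in\cF_p$ has the UCP, then $C_p(R)$ is bounded.

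{\rm (ii)} Suppose $p\ge p_d$. Then $C_p(R)\lesssim_\epsilon R^\epsilon$ for all $\epsilon>0$, and every $V\in\cM_p$ has the UCP.

{\rm (iii)} Suppose $p<d/4$, or $d=4$ and $p<1+c$, where $c>0$ is an absolute constant. Then \eqref{liminf} fails. There are $V\in\cM_p$ and a solution $u\not\equiv0$ of \eqref{ineq} on $\R^n$ that vanishes on a half-space and lies in $W^{2,q}_{\rm loc}$ for all $q<\infty$.
\end{thm}

The theorem has three limitations. It does not give the numerical value of the threshold in (i). Part (ii) is proved for $\cM_p$ and not for $\cF_p$; Remark \ref{torus} describes the obstacle. The solutions in (iii) are complex-valued.

\subsection{Methodology}

The proof has four steps.

Step one (Section \ref{sec:carl}) deduces the UCP from \eqref{liminf}. We localize a Carleman estimate to balls on which its weight is essentially linear, in the spirit of \cite{KT1}, and use norms like those of \cite{HT}. The characteristic set is then a sphere of codimension two. Averaging $V$ at the dual scale, as weights are averaged in \cite{S}, produces a weight on $\R^{n-1}$.

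Step two (Section \ref{sec:conv}) is the converse. From any weight for which the restriction constant is large, we build a solution that turns a harmonic plane wave into one that decays faster. Stacking such transitions is the classical scheme of Pli\'s \cite{P} and Meshkov \cite{M}. The new part is the construction of the transition.

Step three (Section \ref{sec:low}) bounds $C_p(R)$ from below. For $d\ge5$ we use the lattice example of \cite{BBCRV,LR}. For $d=4$ we use the points on the circle that disproved the unit distance conjecture, as presented in \cite{A}. Number fields were brought into weighted restriction theory in \cite{CFKOZZ}.

Step four (Sections \ref{sec:broad} and \ref{sec:ind}) bounds $C_p(R)$ from above by the induction over weights of \cite{S}. We use the $k$-broad estimates of \cite{G,GHI}, and we treat the narrow part by decoupling, as Du and Zhang do in \cite{DZ}. The large values of the weight are removed first, using the decay of $\widehat{d\sigma}$.

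\subsection{Notation}

Points of $\R^n$ are $x=(y,t)\in\R^d\times\R$. We write $A\lesssim B$ if $A\le CB$, and $A\sim B$ if $A\lesssim B\lesssim A$. Constants may depend on $n$ and $p$. The spectrum of $G$ is the support of $\widehat G(\xi)=\int e^{-iy\cdot\xi}G(y)\,dy$. On $\R^m$ we put $\psi_r(x)=r^{-m}(1+|x|/r)^{-2m}$. Quoted results are labelled by letters.

\section{The Fefferman--Phong classes}

Since $\cM_p\subset\cF_p$, part (iii) of Theorem \ref{main} gives the following. Together with \cite{CS,W}, it answers the question of the Introduction in every dimension $n\ge3$.

\begin{coro}
For every $n\ge5$ there is $p>1$ such that unique continuation fails in $\cF_p$. If $n\ge6$, it fails for every $p<(n-1)/4$. In particular, no fixed $p$ works in all dimensions.
\end{coro}

Let $p^*(n)$ be the infimum of those $p\ge1$ for which every $V\in\cM_p$ has the UCP.

\begin{coro}
For $n\ge5$ we have $p^*(n)>1$ and
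\[
\frac{n-1}4\le p^*(n)\le p_{n-1}<\frac{n-2}2 .
\]
Moreover, $p_{n-1}\le n/\sqrt8+O(1)$.
\end{coro}

\begin{proof}
Apply Theorem \ref{main}. The choice $k=2$ gives $p_d\le(d^2-d+2)/(2d+2)$, which is less than $(d-1)/2$ for $d\ge4$. For $k=d/\sqrt2+O(1)$, both terms in the definition of $p_d$ equal $d/\sqrt8+O(1)$.
\end{proof}

For $n=5,6,7$ the upper bounds are $7/5$, $7/4$ and $23/11$.

\section{Preliminaries}

The function $C_p$ is non-decreasing, and $C_p(1)\gtrsim1$. By translation, the same constant serves for every ball of radius $R$, so $C_p(2R)\lesssim C_p(R)$. We use the standard inequality
\begin{equation}\label{lc}
|G|^2\lesssim|G|^2*\psi_{1/\rho}\qquad\text{if $G$ has spectrum in $B(0,\rho)$.}
\end{equation}

\begin{lemma}\label{thick}
Let $R\ge4$, and suppose $W\ge0$ satisfies \eqref{growth} for $1\le r\le R$. If $G\in L^2(\R^d)$ has spectrum in $\{||\xi|-1|\le1/R\}$, then
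\[
\int|G|^2W\lesssim\frac{C_p(R)}R\int|G|^2 .
\]
\end{lemma}

\begin{proof}
By \eqref{lc} we may replace $W$ by $W*\psi_1$. This function is bounded and has the same growth up to a constant. Its restriction to any $R$-ball is therefore a bounded multiple of an element of $\cW_p$.

Cover $\R^d$ by boundedly overlapping $R$-balls $B$. Let $G_B$ be the product of $G$ with a Schwartz function adapted to $B$, of modulus at least $1$ on $B$ and with spectrum in $B(0,1/R)$. In polar coordinates,
\[
G_B(y)=(2\pi)^{-d}\int_{|\rho-1|\le2/R}E\big(\widehat{G_B}(\rho\,\cdot)\big)(\rho y)\,\rho^{d-1}d\rho .
\]
The Minkowski and Cauchy--Schwarz inequalities give $\int_B|G|^2W\lesssim R^{-1}C_p(R)\|G_B\|_2^2$. Now sum over $B$.
\end{proof}

\section{From restriction to unique continuation}\label{sec:carl}

In this section $V\in\cM_p$, and constants may depend on $V$. Adding $1$ to $V$, we may assume that $V\ge1$ and that $\omega_p(V,r)\lesssim r^\eta$ with $0<\eta\le1$. For large $\lambda$, put
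\[
\varepsilon_\lambda^2=\lambda^{-\eta/2}\,C_p(\lambda^{1/2})\log\lambda .
\]
For $\zeta\in\R^n$, the operator $e^{\zeta\cdot x}\Delta e^{-\zeta\cdot x}$ has symbol $q_\zeta(\xi)=|\zeta|^2-|\xi|^2-2i\zeta\cdot\xi$. Let $M_\zeta$ be the Fourier multiplier with symbol $(|q_\zeta|^2+\lambda^3)^{1/2}$.

\begin{lemma}\label{trace}
If $|\zeta|\sim\lambda$, then $\|v\|_{L^2(V)}\lesssim\varepsilon_\lambda\|M_\zeta^{1/2}v\|_2$ for all $v\in H^1(\R^n)$.
\end{lemma}

\begin{proof}
Rotate so that $\zeta=\mu e_n$, and dilate by $\mu$. The potential becomes $V_1(x)=\mu^{-2}V(x/\mu)$, which satisfies $\omega_p(V_1,r)\lesssim(r/\mu)^\eta$ for $r\le\mu$. The symbol of $\mu^{-2}M_\zeta$ becomes comparable to
\[
\big(\operatorname{dist}(\xi,\Sigma)+\mu^{-1/2}\big)(1+|\xi|),\qquad\Sigma=\mathbb S^{d-1}\times\{0\}.
\]
Decompose $v$ according to the dyadic size of the first factor.

Suppose $v$ has spectrum within $1/R$ of $\Sigma$, where $4\le R\le\mu^{1/2}$. Applying \eqref{lc} in $t$, we get
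\[
\int|v|^2V_1\lesssim\iint|v(y,s)|^2W_s(y)\,dy\,ds,\qquad W_s(y)=\int V_1(y,t)\psi_R(t-s)\,dt .
\]
Let $1\le r\le R$. Using H\"older's inequality in $t$ and covering $B(y,r)\times\R$ by $r$-balls, we find $\int_{B(y,r)}W_s^p\lesssim\mu^{-p\eta/2}r^{d-2p}$. Lemma \ref{thick} now gives
\[
\int|v|^2V_1\lesssim\mu^{-\eta/2}C_p(R)\,R^{-1}\|v\|_2^2 .
\]
There are $O(\log\mu)$ pieces of this kind.

If $v$ has spectrum at distance $\sim\rho\gtrsim1$ from $\Sigma$, then \eqref{lc} gives $\int|v|^2V_1\lesssim(\rho\mu)^{-\eta}\rho^2\|v\|_2^2$. Summing all the pieces by the Cauchy--Schwarz inequality proves the lemma.
\end{proof}

Let $\Phi(x)=1/|x|$. As a function of $r=|x|$ it satisfies $\Phi''+\Phi'/r>0$, which is H\"ormander's convexity condition for $\Delta$. So we have the classical Carleman estimate.

\begin{alphthm}[{\cite[Chapter VIII]{H}}]\label{classical}
Let $A\subset\R^n\setminus\{0\}$ be compact, and let $\cP=e^{\lambda\Phi}\Delta e^{-\lambda\Phi}$. For large $\lambda$ and all $v\in H^2$ supported in $A$,
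\[
\lambda^{3/2}\|v\|_2+\lambda^{1/2}\|\nabla v\|_2\lesssim_A\|\cP v\|_2 .
\]
\end{alphthm}

\begin{lemma}\label{carleman}
Let $A\subset\R^n\setminus\{0\}$ be compact. If $\lambda$ is large, $v\in H^1$ is supported in $A$, and $F=\cP v\in L^2(1/V)$, then $\|v\|_{L^2(V)}\lesssim_A\varepsilon_\lambda^2\|F\|_{L^2(1/V)}$.
\end{lemma}

\begin{proof}
Take a partition of unity $\{\chi_j\}$ near $A$, adapted to boundedly overlapping balls $B_j=B(x_j,\lambda^{-1/2})$. Let $\tilde\chi_j$ be a cutoff adapted to $2B_j$ and equal to $1$ on $B_j$. Let $\Phi_j$ be the linearization of $\Phi$ at $x_j$, and put
\[
m_j=e^{\lambda(\Phi-\Phi_j)},\qquad\cP_j=e^{\lambda\Phi_j}\Delta e^{-\lambda\Phi_j},\qquad M_j=M_{\lambda\nabla\Phi(x_j)} .
\]
Then $m_j\sim1$ on $2B_j$, $\cP m_j=m_j\cP_j$, and $M_j^2=\cP_j^*\cP_j+\lambda^3$.

Let $F_j=m_j^{-1}\chi_jF$, $a_j=\|M_j^{-1/2}F_j\|_2$, and $a^2=\sum a_j^2$. The dual form of Lemma \ref{trace} gives $a\lesssim\varepsilon_\lambda\|F\|_{L^2(1/V)}$. So it suffices to show that $\|v\|_{L^2(V)}\lesssim\varepsilon_\lambda a$.

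Put $g_j=\cP_j^*M_j^{-2}F_j$. Then $\|M_j^{1/2}g_j\|_2\le a_j$ and
\[
\|\cP_jg_j-F_j\|_2=\lambda^3\|M_j^{-2}F_j\|_2\le\lambda^{3/4}a_j .
\]
The symbol of $M_j^{1/2}$ is $\gtrsim\lambda^{-1/4}(\lambda+|\xi|)$, so
\[
\|[\cP_j,\tilde\chi_j]g_j\|_2\lesssim\lambda^{3/2}\|g_j\|_2+\lambda^{1/2}\|\nabla g_j\|_2\lesssim\lambda^{3/4}a_j .
\]
Hence $v_1=\sum m_j\tilde\chi_jg_j$ satisfies $\cP v_1=F+e$ with $\|e\|_2\lesssim\lambda^{3/4}a$. By Lemma \ref{trace}, $\|v_1\|_{L^2(V)}\lesssim\varepsilon_\lambda a$.

The function $v_2=v_1-v$ is supported near $A$ and solves $\cP v_2=e$, so it lies in $H^2$. Let $h_j=m_j^{-1}\chi_jv_2$. Since $\cP_jh_j=m_j^{-1}\cP(\chi_jv_2)$, Theorem \ref{classical} gives
\[
\sum\|M_jh_j\|_2^2\lesssim\|e\|_2^2+\lambda^3\|v_2\|_2^2+\lambda\|\nabla v_2\|_2^2\lesssim\lambda^{3/2}a^2 .
\]
Thus $\sum\|M_j^{1/2}h_j\|_2^2\lesssim a^2$, and Lemma \ref{trace} gives $\|v_2\|_{L^2(V)}\lesssim\varepsilon_\lambda a$.
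\end{proof}

\begin{prop}\label{suff}
If \eqref{liminf} holds, then every $V\in\cM_p$ has the UCP.
\end{prop}

\begin{proof}
Suppose $u$ violates the UCP. After a translation, there is $\rho>0$ such that $u=0$ for $|x|<\rho$, the sphere $|x|=\rho$ meets $\operatorname{supp}u$, and $\{|x|\le2\rho\}\subset\Omega$. Take $\chi\in C_0^\infty(B(0,2\rho))$ equal to $1$ on $B(0,3\rho/2)$, and put $v=e^{\lambda\Phi}\chi u$. By Lemma \ref{trace}, $v\in L^2(V)$. By \eqref{ineq} and Lemma \ref{carleman},
\[
\|v\|_{L^2(V)}\lesssim\varepsilon_\lambda^2\Big(\|v\|_{L^2(V)}+e^{2\lambda/(3\rho)}\|[\Delta,\chi]u\|_2\Big).
\]
By \eqref{liminf}, $\varepsilon_\lambda\to0$ along a sequence $\lambda\to\infty$. Along this sequence $\|e^{\lambda\Phi}\chi u\|_2\lesssim e^{2\lambda/(3\rho)}$. Hence $u=0$ for $|x|<3\rho/2$, a contradiction.
\end{proof}

\section{From unique continuation to restriction}\label{sec:conv}

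We first find a near-extremizer that stays away from zero on its source. Note that $EE^*$ is convolution with a real even function.

\begin{lemma}\label{seed}
For large $R$ there are $W\in\cW_p$ supported in $B(0,R)$ and a real function $F\ne0$ such that $\phi=EE^*F$ satisfies
\[
|F|\le\frac{4W|\phi|}{C_p(R)},\qquad\text{and}\qquad|\phi|>R^{-d}\ \text{ on }\{F\ne0\}.
\]
Also, $\|F\|_2\le1$ and $\|F\|_1+\|F\|_\infty+\|\nabla\phi\|_\infty\lesssim R^{d/2}$.
\end{lemma}

\begin{proof}
Choose $W$ so that the compact positive operator $T=W^{1/2}EE^*W^{1/2}$ has norm at least $C_p(R)/2$. On the unit ball of real $L^2$, the functional
\[
\langle Tg,g\rangle-2R^{-d}\int W^{1/2}|g|
\]
is weakly upper semicontinuous. Let $g$ be a maximizer. The second term is $O(R^{-d/2})$, so the maximum is at least $C_p(R)/4$.

Put $F=W^{1/2}g$ and $\phi=EE^*F$. Since the quadratic term is convex, $g$ also maximizes
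\[
h\mapsto\int W^{1/2}\big(\phi h-R^{-d}|h|\big)
\]
on the unit ball, with a maximum $\nu\ge C_p(R)/4$. The case of equality in the Cauchy--Schwarz inequality gives
\[
F=\nu^{-1}W\,(|\phi|-R^{-d})_+\operatorname{sgn}\phi .
\]
All the claims follow, because $\|\phi\|_\infty+\|\nabla\phi\|_\infty\lesssim\|F\|_1\lesssim R^{d/2}$.
\end{proof}

\subsection{One transition}

Let $R$ be a large integer, and put $\ell=R^{3d}$ and $H=\ell^3$. Let $P$ be a positive multiple of $40H$ with $\log P\le R$, and put
\[
\delta=\frac1{40H},\qquad J=\lceil P\log^2P\rceil,\qquad D=\frac J\delta=40JH .
\]
We regard the functions $W$ and $F$ of Lemma \ref{seed} as functions on the torus $\mathbb T=(\R/2\pi P\Z)^d$, whose frequencies are $\xi\in P^{-1}\Z^d$. Let
\[
\cL=e^t\Delta e^{-t}=\Delta_y+(\partial_t-1)^2,\qquad b_\pm=e^{\mp\delta t+i(1\pm\delta)y_1}.
\]
The functions $b_\pm$ are defined on $\mathbb T\times\R$, and $\cL b_\pm=0$.

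\begin{prop}\label{stage}
There is a function $w$ on $\mathbb T\times\R$, lying in $W^{2,q}_{\rm loc}$ for all $q<\infty$, such that $w=b_\pm$ for $\pm t\ge D-1$, $|w|\le e^{2J}$, and
\[
|\cL w|\lesssim\Big(\frac{W(y)}{C_p(R)}+e^{-J/2}\Big)|w| .
\]
\end{prop}

\begin{proof}
\emph{A right inverse of $\cL$.} The operator $(\partial_t-1)^2-a^2$ has the fundamental solution
\[
k_a(t)=-\frac{e^{t-a|t|}}{2a}\quad(a\ge1),\qquad k_a(t)=1_{\{t<0\}}\,e^t\,\frac{\sinh a|t|}a\quad(0\le a<1),
\]
with the limiting value at $a=0$. Note that $|k_a|\le1$. If $g$ is bounded and has bounded support in $t$, define $\cG g$ by convolving the $\xi$-th Fourier coefficient of $g$ with $k_{|\xi|}$. Then $\cL\cG g=g$, the operator $\cG$ preserves real functions, and
\[
\|\cG g(\cdot,t)\|_{L^2(\mathbb T)}\le\int\|g(\cdot,s)\|_{L^2(\mathbb T)}\,ds .
\]

If $I$ is an interval and $\operatorname{dist}(t,I)\ge1$, then $\cG(F1_I)(y,t)=\int_I\Gamma(y,t-\tau)\,d\tau$, where
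\[
\Gamma(y,t)=(2\pi P)^{-d}\sum_\xi\widehat F(\xi)e^{iy\cdot\xi}k_{|\xi|}(t).
\]
Let $A_+=\{1\le|\xi|<3/2\}$, $A_-=\{1/2<|\xi|<1\}$, and $s_\xi=||\xi|-1|$. For $\pm t\ge1$ we have
\begin{equation}\label{modes}
\Gamma(y,t)=\mp(2\pi P)^{-d}\sum_{\xi\in A_\pm}\frac{\widehat F(\xi)e^{iy\cdot\xi}}{2|\xi|}\,e^{-s_\xi|t|}+O(R^de^{-|t|/3}).
\end{equation}
For $|y|\le2R$, the function $\widehat F(\xi)e^{iy\cdot\xi}$ and its $\xi$-gradient are $O(R^d)$, and its integral over the unit sphere is $\phi(y)$. Replacing the sum by an integral and using polar coordinates, we obtain
\begin{equation}\label{axis}
\Gamma(y,t)=-\frac{\phi(y)}{2(2\pi)^d\,t}+O\Big(\frac{R^d}{\ell^2}+\frac{R^d\ell}P\Big)\qquad(|y|\le2R,\ \ell\le|t|\le3\ell).
\end{equation}
Since $P\ge\ell^3$, the error is $O(R^{-2d}/\ell)$.

\emph{A solution that does not vanish on its source.} Let $I_1=[0,\ell]$, $I_2=[2\ell,3\ell]$, $I=I_1\cup I_2$, and
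\[
v=\cG(F1_{I_1})+i\,\cG(F1_{I_2}).
\]
The $L^2$ bound and interior elliptic estimates give $|v|\lesssim\ell$. Let
\[
Z=\{y:|y|\le2R,\ |\phi(y)|\ge R^{-d}/2\}.
\]
By Lemma \ref{seed}, $Z$ contains $\{F\ne0\}$ and some ball $B(y_0,R^{-2d})$. Integrating \eqref{axis}, we see that $|\operatorname{Re}v|\gtrsim|\phi|$ on $Z\times I_2$ and $|\operatorname{Im}v|\gtrsim|\phi|$ on $Z\times I_1$. Thus
\begin{equation}\label{vlow}
|v|\gtrsim|\phi|\quad\text{on }Z\times I .
\end{equation}

\emph{Removing the far field.} Put
\[
U(y,t)=\sum_{j=0}^J(-1)^j\binom Jj v(y,t-jH).
\]
We claim that
\begin{gather}
|U|\gtrsim\binom Jj|\phi|\quad\text{on }Z\times(jH+I),\quad 0\le j\le J,\label{Ulow}\\
|U|+|\nabla U|\lesssim R^d\ell\,e^{-4J}\quad\text{for }|t|\ge33JH.\label{Ufar}
\end{gather}
Taylor's formula for $(1-z)^J$ gives, for $0<z\le1$ and $j<J$,
\begin{align*}
\Big|\sum_{m>j}(-1)^m\binom Jm z^{m-j}\Big|&=\binom Jj\frac{J-j}{z^j}\int_0^z(z-s)^j(1-s)^{J-j-1}ds\\
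&\le\binom Jj\min(1,Jz).
\end{align*}
By symmetry, the same bound holds for the sum over $m<j$ with $z^{j-m}$ in place of $z^{m-j}$.

Let $t\in jH+I$. In the terms of $U$ with index $m\ne j$, insert \eqref{modes} and use these bounds with $z=e^{-s_\xi H}$. For the error in \eqref{modes}, use $\binom Jm\le J^{|m-j|}\binom Jj$. The sum of these terms has modulus at most a constant times
\[
\binom JjR^d\ell\,\Big(P^{-d}\sum_{\xi\in A_+\cup A_-}e^{3\ell s_\xi}\min(1,Je^{-s_\xi H})+Je^{-H/6}\Big).
\]
The summand is $O(1)$ if $s_\xi\le2(\log J)/H$, and at most $e^{-s_\xi H/4}$ otherwise. Also $P^{-d}\#\{s_\xi\le s\}\lesssim s+1/P$ for $s\le1/2$. So the bracket is $O((\log J)/H)$, and the whole expression is $O(\binom JjR^{-2d})$. With \eqref{vlow}, this proves \eqref{Ulow}.

If $|t|\ge32JH$, all $J+1$ terms involve the same set $A_\pm$, and we sum them by the binomial theorem. Each mode acquires a factor of modulus at most
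\[
(1-e^{-s_\xi H})^Je^{-30Js_\xi H}\le\big(\sup_{s\ge0}se^{-30s}\big)^J\le e^{-4J}.
\]
The errors contribute $O(2^JR^d\ell e^{-10JH})$. This proves \eqref{Ufar}; the gradient bound follows because $\cL U=0$ in this region.

\emph{Switching the plane wave.} Let $\chi(t)$ be smooth, with values in $[0,1]$, equal to $0$ for $t\le0$ and to $1$ for $t\ge1$. Put $b=(1-\chi)b_-+\chi b_+$. Then $\cL b$ is bounded, is supported in $0\le t\le1$, and has frequencies $|\xi|\le2$. We move this source into $Z$ by the moment method of control theory.

Put $\rho=R^{-2d}/d$ and $N=10P+2$. Let $\beta$ be the $N$-fold convolution of the uniform probability density on $[0,\rho/N]$. Then $|\beta^{(m)}|\le(2N/\rho)^{m+1}$ for $m\le10P$. On $\R/2\pi P\Z$, the function
\[
2\pi P\prod_{m=1}^{5P}\Big(1+\frac{P^2}{m^2}\partial^2\Big)\beta
\]
has mean $1$ and has no frequencies with $0<|\xi|\le5$. A translate of the $d$-fold tensor product is a function $\theta$ on $\mathbb T$ with the same two properties, supported in $B(y_0,R^{-2d})\subset Z$, and satisfying $|\theta|\le e^{CP\log P}$.

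Put $c=\cG((\theta-1)\cL b)$. Only frequencies $|\xi|>3$ occur, and for these $|k_{|\xi|}(t)|\le e^{-2|t|}$. By Plancherel's theorem and interior estimates,
\[
\cL(b+c)=\theta\cL b,\qquad|\theta\cL b|\le e^{J/4},\qquad|c|+|\nabla c|\le e^{J/4-2|t|}.
\]

\emph{Conclusion.} Let $\zeta(t)\in[0,1]$ be a cutoff with $O(1)$ derivatives, equal to $1$ for $|t|\le D-2$ and to $0$ for $|t|\ge D-1$. Define
\[
w=b+\zeta\,(c+e^JU).
\]
The regularity of $w$, its values for $|t|\ge D-1$, and the bound $|w|\le e^{2J}$ are clear.

For $|t|\le D-2$ we have $\cL w=\theta\cL b+e^J\cL U$, which vanishes outside the sets $Z\times(jH+I)$. On the $j$-th set, \eqref{Ulow} gives $|w|\gtrsim e^J\binom Jj|\phi|\gtrsim e^JR^{-d}$. Hence $|\theta\cL b|\lesssim e^{-J/2}|w|$ there, and
\[
e^J|\cL U|=e^J\binom Jj|F|\lesssim\frac{W|w|}{C_p(R)} .
\]
For $D-2\le|t|\le D-1$ we have $|b|\ge e^{-J}$. By \eqref{Ufar}, $c+e^JU$ and its gradient are $O(e^{-2J})$ there, and $\cL(c+e^JU)=0$. So $|\cL w|\lesssim e^{-J}|w|$ in this region.
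\end{proof}

\subsection{Stacking the transitions}

\begin{prop}\label{nec}
Suppose $C_p(R)$ is unbounded. Then there are $V\in\cF_p$ and a solution $u\not\equiv0$ of \eqref{ineq} on $\R^n$ that vanishes on a half-space and lies in $W^{2,q}_{\rm loc}$ for all $q<\infty$. If \eqref{liminf} fails, then $V\in\cM_p$.
\end{prop}

\begin{proof}
Fix a small $\gamma>0$. For large $\Lambda$, let $R=\lfloor\Lambda^\gamma\rfloor$, and let $P$ be the least multiple of $40H$ exceeding $\Lambda^{1-20d\gamma}$. Since $2p<d$, we can choose $\gamma$ so that $P\sim\Lambda^{1-20d\gamma}$ and
\begin{equation}\label{sparse}
(R/P)^d\le\Lambda^{-2p}.
\end{equation}
Start with a large $\Lambda_1$. Give the index $j$ to the objects of Proposition \ref{stage} that correspond to $\Lambda_j$, and define
\[
\lambda_j=\frac{\Lambda_j}{1-\delta_j},\qquad\Lambda_{j+1}=(1+\delta_j)\lambda_j .
\]
Then $\Lambda_j\to\infty$, and $O(H)$ of the $\Lambda_j$ lie in $[\Lambda,2\Lambda]$. The sum of $D_j/\lambda_j$ over these indices is
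\[
\lesssim H^2J/\Lambda\lesssim\Lambda^{-2d\gamma}\log^2\Lambda .
\]
Therefore consecutive intervals of lengths $2D_j/\lambda_j$, with centers $t_j$, fill a bounded interval $[0,T)$. For $t$ in the $j$-th interval and $y\in\R^d$, put
\[
u=a_je^{-\lambda_j(t-t_j)}w_j\big(\lambda_jy,\lambda_j(t-t_j)\big),\qquad V=C\lambda_j^2\Big(\frac{W_j(\lambda_jy)}{C_p(R_j)}+e^{-J_j/2}\Big),
\]
where $w_j$ and $W_j$ are extended periodically. Then \eqref{ineq} holds if $C$ is large.

Near the two ends of the interval, $u$ is a positive multiple of $e^{-\Lambda_j(t-iy_1)}$ and of $e^{-\Lambda_{j+1}(t-iy_1)}$, respectively. Set $u=e^{-\Lambda_1(t-iy_1)}$ for $t\le0$, and choose the $a_j>0$ so that the pieces match. Set $u=0$ for $t\ge T$, and $V=0$ for $t\notin[0,T)$.

From one end of the $j$-th interval to the other, $|u|$ decreases by the factor $e^{-2D_j}$. Inside the interval, it is at most $e^{3J_j}$ times its initial value. Since $J_j=o(D_{j-1})$, we have $|u|\le e^{-D_{j-1}}$ there. Also $V\lesssim\lambda_j^2$. So $u$, $\Delta u$ and, by interior estimates, $\nabla u$ tend to zero uniformly as $t\uparrow T$. Hence $u\in C^1$, $\Delta u$ is locally bounded, and \eqref{ineq} holds on $\R^n$.

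It remains to estimate $V$. Consider the average of $W_j^p$ over a $\rho$-ball of $\R^d$. It is $\lesssim\min(1,\rho^{-2p})$ for $\rho\le P_j$ by \eqref{growth}, and the same holds for $P_j\le\rho\le\lambda_j$ by \eqref{sparse}. Also $e^{-J_j/2}\le\lambda_j^{-3}$. Applying this for each fixed $t$, we get
\[
\omega_p(V,r)\lesssim\sup_j\Big(\frac1{C_p(R_j)}+\frac1{\lambda_j}\Big)\min(1,\lambda_j^2r^2)\qquad(r\le1).
\]
Since $C_p(R_j)\to\infty$, this tends to zero with $r$. If \eqref{liminf} fails, the first factor is $O(\lambda_j^{-\eta})$ for some $0<\eta\le1$, and then $\omega_p(V,r)\lesssim r^\eta$.
\end{proof}

\section{Lower bounds for the restriction constant}\label{sec:low}

\begin{lemma}\label{lattice}
We have $C_p(R)\gtrsim R^{1-4p/d}$.
\end{lemma}

\begin{proof}[Proof {\rm(\cite{BBCRV,LR})}]
We may assume that $p<d/4$ and $R$ is large. By pigeonholing, there is $m\sim R^{2p/d}$ such that $\Xi=\mathbb S^{d-1}\cap m^{-1}\Z^d$ has $\gtrsim m^{d-2}$ points. Let $f$ be the indicator of the disjoint caps of radius $1/(10R)$ centered at these points. Let $X$ be the part of $B(0,R)$ within $1/10$ of $2\pi m\Z^d$.

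For $r\ge1$ we have $|X\cap B(y,r)|\lesssim1+(\min(r,R)/m)^d\lesssim r^{d-2p}$. So a constant multiple of $1_X$ is in $\cW_p$. On $X$ we have $|Ef|\gtrsim\|f\|_1=\|f\|_2^2$. Therefore
\[
C_p(R)\gtrsim|X|\,\|f\|_2^2\gtrsim(R/m)^d\,m^{d-2}R^{1-d}=R/m^2.\qedhere
\]
\end{proof}

For $d=4$ we need the following consequence of the Golod--Shafarevich theorem.

\begin{alphthm}[see \cite{HM,A}]\label{tower}
There is a constant $C$ such that, for each $N=2,4,8,\dots$, some totally real number field of degree $N$ has discriminant at most $C^N$ and has the prime $5$ completely split.
\end{alphthm}

Indeed, take a real quadratic field in which $5$ splits and sufficiently many primes ramify. Its maximal totally real unramified $2$-extension in which $5$ splits completely is infinite.

\begin{lemma}\label{four}
If $d=4$, there is $c>0$ such that $C_p(R)\gtrsim R^c$ for $1\le p<1+c$.
\end{lemma}

\begin{proof}
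The first paragraph follows \cite{A}. Adjoin $i$ to a field from Theorem \ref{tower} to get a field $\mathbb K\subset\mathbb C=\R^2$. By Minkowski's bound, its class number is at most $C_0^N$. Write $(5)=\prod_{s=1}^N\mathfrak p_s\bar{\mathfrak p}_s$, and fix an integer $m\ge2C_0$. At least $2^N$ of the ideals $\prod_s\mathfrak p_s^{e_s}\bar{\mathfrak p}_s^{\,m-e_s}$, $0\le e_s\le m$, lie in one class. Divide them by one of their number, choose generators $\alpha$ of the quotients, and form the numbers $\alpha/\bar\alpha$. These have distinct valuations. We obtain a set $\Xi\subset5^{-2m}\mathcal O_{\mathbb K}$ of $2^N$ numbers that have modulus $1$ in every embedding.

Non-zero algebraic integers have norm at least $1$. So the points of $5^{-2m}\mathcal O_{\mathbb K}$ are $5^{-2m}$-separated in the sup norm of $\mathbb C^N$. The set $j\Xi$ of $j$-fold sums thus has at most $(3j5^{2m})^{2N}$ elements. Fix $j$ with $(3j5^{2m})^{2/j}\le4/3$. The norm bound also shows that each non-zero signed sum of at most $2j+2$ elements of $\Xi$ has modulus at least $C_1^{-N}$.

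Let $\varphi(y')=\sum_{\xi\in\Xi}e^{iy'\cdot\xi}$ on $\R^2$, and let $\mu_l$ be the mean value of $|\varphi|^{2l}$. Then $\mu_1=2^N$, and $\mu_j\ge\mu_1^{2j}/\#(j\Xi)$ by the Cauchy--Schwarz inequality. By H\"older's inequality,
\[
\mu_{j+1}/\mu_j\ge\mu_j^{1/j}\ge(3/2)^N\mu_1 .
\]
Take $R=C_2^N$ with $C_2$ large. Fix a non-zero Schwartz function $\chi$ on $\R^2$ with spectrum in $B(0,1/10)$. For $(y',y'')\in\R^2\times\R^2$, put
\[
G=\varphi(y')\,\chi\Big(\frac{y'}R\Big)\chi\Big(\frac{y''}{\sqrt R}\Big),\qquad W=\frac{|\varphi(y')|^{2j}}{R\mu_j}\,1_{\{|y''|\le\sqrt R\}} .
\]
The non-zero frequencies of $|\varphi|^{2l}$, $l\le j+1$, have modulus greater than $R^{-1/2}$. Using a band-limited majorant, we see that the integral of $|\varphi|^{2j}/\mu_j$ over any $r$-disc is $\lesssim\max(r^2,R)$. So $\int_{B(y,r)}W\lesssim r^2$ for all $r$. For the same reason, $\int|G|^2\sim\mu_1R^3$ and $\int|G|^2W\sim R^2\mu_{j+1}/\mu_j$.

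The spectrum of $G$ lies within $1/R$ of $\mathbb S^3$. Lemma \ref{thick} therefore gives $C_p(R)\gtrsim(3/2)^N$ for $p=1$. As $N$ runs through the powers of $2$, monotonicity gives $C_p(R)\gtrsim R^\kappa$ for $p=1$, some $\kappa>0$, and all $R\ge1$. Finally, if $W\in\cW_1$ is supported in $B(0,R)$, then $R^{-2(p-1)/p}W\in\cW_p$. This proves the lemma.
\end{proof}

\begin{remark}\label{torus}
Suppose every $V\in\cF_p$ has the UCP for some $1<p\le(n-4)/2$, so that $C_p$ is bounded. Let $\varphi$ be an eigenfunction of a flat three-dimensional torus, dilated to frequency $1$. Let $w\ge0$ be bounded and periodic, with $w^p$ of mean $1$. Define $G$ as above on $\R^3\times\R^{d-3}$, and take $W=R^{-1}w(y')1_{\{|y''|\le\sqrt R\}}$. Letting $R\to\infty$ in Lemma \ref{thick} gives $\|\varphi\|_{2p/(p-1)}\lesssim\|\varphi\|_2$ in normalized norms, uniformly in the eigenvalue. As far as we know, such a bound is open for every exponent greater than $2$.
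\end{remark}

\section{The broad and narrow parts}\label{sec:broad}

Fix $\epsilon>0$ and an integer $2\le k\le d$. Call a smooth function $h$ on $B(0,2)\subset\R^{d-1}$ \emph{elliptic} if $h(0)=0$, $\nabla h(0)=0$, and $\|h-|\xi|^2/2\|_{C^N}\le c_0$. Here $N$ is large and $c_0$ is small, depending on $d$ and $\epsilon$. Fix $a\in C_0^\infty(B(0,1))$ with $a=1$ on $B(0,1/2)$, and let
\[
E_hf(y)=\int e^{i(y'\cdot\xi+y_dh(\xi))}a(\xi)f(\xi)\,d\xi,\qquad y=(y',y_d)\in\R^d .
\]
All the estimates below are uniform over elliptic $h$.

Let $K$ be large. Cover $B(0,1)$ by boundedly overlapping balls $\tau$ of radius $1/K$, and write $f=\sum f_\tau$ using a partition of unity. We say $\tau$ is \emph{close} to a subspace $\Pi\subset\R^d$ if, for some $\xi\in\tau$, the vector $(-\nabla h(\xi),1)$ makes an angle at most $1/K$ with $\Pi$. Tile $\R^d$ by cubes $Q$ of diameter $K^2$. For $m\in\Z^d$, let $Q_m$ be the translate of $Q$ by $m$ times its side length.

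Polynomial partitioning enters through the following theorem. It is due to Guth \cite{G} for the paraboloid, and to Guth, Hickman and Iliopoulou \cite{GHI} in general.

\begin{alphthm}\label{broad}
Let $\bar q=2(d+k)/(d+k-2)$. There is an integer $A=A(d,\epsilon)$, independent of $K$, with the following property. Put
\[
\mu(Q)=\min_{\Pi_1,\dots,\Pi_A}\ \max_{\tau\text{ close to no }\Pi_l}\ \int_Q|E_hf_\tau|^{\bar q},
\]
where the $\Pi_l$ are subspaces of dimension $k-1$. Then, for $R\ge K^2$,
\[
\Big(\sum_{Q\cap B(0,R)\ne\emptyset}\mu(Q)\Big)^{2/\bar q}\lesssim_{\epsilon,K}R^\epsilon\|f\|_2^2 .
\]
\end{alphthm}

\begin{alphthm}[Bourgain--Demeter \cite{BD}]\label{dec}
Let $S\subset\R^l$, $l\ge2$, be a compact smooth hypersurface with positive definite second fundamental form. Let $G_\tau$ have spectrum in the $O(K^{-2})$-neighborhoods of boundedly overlapping $O(1/K)$-caps of $S$. For $2\le q\le2(l+1)/(l-1)$,
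\[
\Big\|\sum G_\tau\Big\|_q^2\lesssim_\epsilon K^{\epsilon/2}\sum\|G_\tau\|_q^2 .
\]
The constant is uniform under uniform $C^3$ and curvature bounds.
\end{alphthm}

\begin{lemma}\label{narrow}
Let $\mathcal T$ be a set of balls $\tau$ close to a subspace $\Pi$ of dimension $k-1$. Let $2\le q<\infty$ and $q\le2k/(k-2)$. Then
\[
\Big\|\sum_{\tau\in\mathcal T}E_hf_\tau\Big\|_{L^q(Q)}^2\lesssim_\epsilon K^{\epsilon/2}\sum_{\tau\in\mathcal T}\sum_{m\in\Z^d}(1+|m|)^{-2d}\|E_hf_\tau\|_{L^q(Q_m)}^2 .
\]
\end{lemma}

\begin{proof}
On the balls of $\mathcal T$, $\nabla h$ lies within $O(1/K)$ of an affine $(k-2)$-plane. If $k=2$, there are $O(1)$ such balls and the claim is trivial.

Otherwise, rotate and write $\xi=(\xi_1,\xi_2)\in\R^{k-2}\times\R^{d-k+1}$, so that $\nabla_{\xi_2}h=b+O(1/K)$ on these balls for some bounded vector $b$. Let $\xi_2=g(\xi_1)$ solve $\nabla_{\xi_2}h=b$, and put $\tilde h(\xi_1)=h(\xi_1,g(\xi_1))-b\cdot g(\xi_1)$. The Hessian of $\tilde h$ is a Schur complement of $\nabla^2h$, so it is close to the identity. On the balls of $\mathcal T$,
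\[
\xi_2=g(\xi_1)+O(K^{-1}),\qquad h(\xi)-b\cdot\xi_2=\tilde h(\xi_1)+O(K^{-2}).
\]
In particular, their projections to the $\xi_1$-space overlap boundedly.

Multiply each $E_hf_\tau$ by a Schwartz function adapted to $Q$ with spectrum in $B(0,K^{-2})$. Write $y'=(y_1,y_2)$ accordingly, and apply Theorem \ref{dec}, with $l=k-1$, on each plane $y_2+y_db=\text{const}$. Integrating over these planes and using Minkowski's inequality gives the claim.
\end{proof}

\section{Parabolic scaling and the induction over weights}\label{sec:ind}

\begin{prop}\label{upper}
If $d\ge4$ and $p_d\le p<d/2$, then $C_p(R)\lesssim_\epsilon R^\epsilon$ for all $\epsilon>0$.
\end{prop}

\begin{proof}
Let $k$ attain the minimum in the definition of $p_d$, and put $s=(d-1)/(d+k-2)$. The hypothesis says that
\begin{equation}\label{numer}
p\ge\frac k2,\qquad p(2-s)+s\ge\frac{d+1}2 .
\end{equation}
In particular $p>1$, and $q=2p/(p-1)$ is admissible in Lemma \ref{narrow}.

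Let $K$ be a large constant, to be chosen in terms of $\epsilon$. Call $W\ge0$ \emph{admissible} if it satisfies \eqref{growth} for $r\ge K^2$; it need not be bounded. Let $\cD(R)$ be the best constant in
\[
\int|E_hf|^2W\le\cD(R)\|f\|_2^2
\]
over all elliptic $h$ and all admissible $W$ supported in a ball of radius $R$. It is finite and non-decreasing. The sphere is a finite union of affine images of elliptic graphs over $B(0,1/2)$. So it suffices to prove that $\cD(R)\lesssim_\epsilon R^\epsilon$.

Let $R\ge K^3$, and let $W$ be admissible and, after a translation, supported in $B(0,R)$. Write $W=W_1+W_2$ with $W_1=W1_{\{W>R^{-s}\}}$. By \eqref{numer},
\begin{align}
\int W_1&\le R^{s(p-1)+d-2p}\le R^{(d-1)/2},\label{high}\\
\int W_2^{(d+k)/2}&\le R^{-s((d+k)/2-p)+d-2p}\le1.\label{low}
\end{align}

\emph{The large values.} We bound the norm of $W_1^{1/2}E_hE_h^*W_1^{1/2}$. Split this operator into blocks using a grid of cubes of diameter $R/K$. Each block has norm at most $\cD(R/K)$, so the blocks from equal or adjacent cubes contribute $O(\cD(R/K))$ together. On the other blocks, stationary phase bounds the kernel of $E_hE_h^*$ by $C(R/K)^{-(d-1)/2}$. By \eqref{high}, their sum has Hilbert--Schmidt norm $O(K^d)$. Thus
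\begin{equation}\label{one}
\int|E_hf|^2W_1\lesssim\big(\cD(R/K)+K^d\big)\|f\|_2^2 .
\end{equation}

\emph{The broad part.} For each $Q$, choose subspaces $\Pi_1,\dots,\Pi_A$ that attain $\mu(Q)$. Since $2/\bar q+2/(d+k)=1$, H\"older's inequality shows that the balls $\tau$ close to none of them contribute to $\int|E_hf|^2W_2$ at most
\begin{equation}\label{two}
C_K\sum_Q\|W_2\|_{L^{(d+k)/2}(Q)}\,\mu(Q)^{2/\bar q}\lesssim_{\epsilon,K}R^\epsilon\|f\|_2^2 .
\end{equation}
Here we used \eqref{low} and Theorem \ref{broad}.

\emph{The narrow part.} For each $Q$, split the other balls $\tau$ into $A$ families, each close to one $\Pi_l$. By H\"older's inequality and Lemma \ref{narrow}, they contribute at most
\begin{equation}\label{three}
C_\epsilon K^{\epsilon/2}\sum_\tau\sum_{m\in\Z^d}(1+|m|)^{-2d}\sum_Q\|W\|_{L^p(Q)}\|E_hf_\tau\|_{L^q(Q_m)}^2 .
\end{equation}
Fix $\tau$ and $m$. By duality, the inner sum equals $\int|E_hf_\tau|^2W'$ for some $W'\ge0$ with $\|W'\|_{L^p(Q_m)}=\|W\|_{L^p(Q)}$ for every $Q$. Thus $W'$ is supported in a ball of radius $2R$, and it is admissible up to a constant independent of $K$.

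Let $\xi_0$ be the center of $\tau$, and let $B=4(\nabla^2h(\xi_0))^{-1/2}$. Define
\begin{gather*}
h_1(\eta)=\frac{K^2}{16}\Big(h(\xi_0+K^{-1}B\eta)-h(\xi_0)-K^{-1}\nabla h(\xi_0)\cdot B\eta\Big),\\
Ty=\Big(K^{-1}B\big(y'+y_d\nabla h(\xi_0)\big),\ 16K^{-2}y_d\Big).
\end{gather*}
For large $K$, the function $h_1$ is elliptic. The substitution $\xi=\xi_0+K^{-1}B\eta$ maps $\tau$ into $B(0,1/2)$. It gives $|E_hf_\tau(y)|=K^{-(d-1)/2}|E_{h_1}g(Ty)|$ with $\|g\|_2\lesssim\|f_\tau\|_2$. As $|\det T|\sim K^{-d-1}$,
\[
\int|E_hf_\tau|^2W'\sim\int|E_{h_1}g|^2W'',\qquad W''=K^2\,W'\circ T^{-1}.
\]
The preimage under $T$ of an $r$-ball is covered by $O(K)$ balls of radius $Kr$. So for $r\ge K^2$,
\[
\int_{B(y,r)}(W'')^p\lesssim K^{2p-d-1}\cdot K\cdot(Kr)^{d-2p}=r^{d-2p}.
\]
Hence $W''$ is admissible up to a constant independent of $K$. It is supported in a ball of radius $CR/K$. Therefore \eqref{three} is at most $C_\epsilon K^{\epsilon/2}\cD(CR/K)\|f\|_2^2$.

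Combining this with \eqref{one} and \eqref{two}, we arrive at
\[
\cD(R)\le C_\epsilon K^{\epsilon/2}\,\cD(CR/K)+C_{\epsilon,K}R^\epsilon\qquad(R\ge K^3).
\]
Choose $K\ge2C$ so large that $C_\epsilon K^{\epsilon/2}(C/K)^\epsilon\le1/2$. Induction on $R$ then gives $\cD(R)\lesssim_\epsilon R^\epsilon$.
\end{proof}

\section{Proof of Theorem \ref{main}}

(i) If \eqref{liminf} holds, apply Proposition \ref{suff}. If it fails, Proposition \ref{nec} gives a potential in $\cM_p$ without the UCP. The statement about $\cF_p$ also follows from Proposition \ref{nec}.

(ii) Proposition \ref{upper} gives the bound on $C_p(R)$, and hence \eqref{liminf}. Now apply (i).

(iii) By Lemma \ref{lattice} or Lemma \ref{four}, $C_p(R)$ grows at least like a positive power of $R$. Proposition \ref{nec} provides $V$ and $u$. \qed

\end{document}
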